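\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\F}{\mathbb F}
\newcommand{\e}{\epsilon}
\newcommand{\Qs}{Q_{\rm stab}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\title{On the stabilizer capacity of a Pauli channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that stabilizer codes do not achieve the quantum capacity of all Pauli channels. Following Samorodnitsky's work on the entropy of noisy functions, we compare entropies of a linear code under noise with dimensions of its subcodes on random sets of coordinates. This gives converse bounds which hold for every stabilizer code, degenerate or not, and which other codes violate.

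\medskip\noindent The first example is the depolarizing channel $\rho \mapsto (1-\e)\rho + \e I/d$ on one qudit of prime dimension $d$. For every $\e<1/2$, stabilizer codes exceed the hashing rate by at most $O_\e(\log\log d/\log d)$. For $1/3 \le \e<1/2$ and large $d$, the capacity exceeds the hashing rate by a positive constant, which approaches one qubit per channel use as $\e \to 1/2$.

\medskip\noindent For the qubit depolarizing channel with error probability at most $1/10$, the best rate of stabilizer codes is exactly the hashing rate, even with the help of a $50\%$ erasure channel. This gives a second example, on three qubits.

\medskip\noindent Finally, we describe a nine-qubit Pauli channel of positive capacity over which no stabilizer code, of any length, transmits even one qubit with entanglement fidelity above $5/8$.
\end{abstract}

\section{Introduction}

Linear codes achieve the capacity of every classical channel that adds independent noise over a finite field. The quantum counterparts of such channels are the Pauli channels, and the counterparts of linear codes are the stabilizer codes. Write $Q$ for the quantum capacity, and $\Qs$ for the best rate of reliable transmission by stabilizer codes. Our subject is the following question.

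\begin{question}\label{q:main}
Is $\Qs = Q$ for every Pauli channel?
\end{question}

Random stabilizer codes achieve the hashing rate \cite{BDSW,Got}. Shor and Smolin, and DiVincenzo, Shor, and Smolin, found that degenerate stabilizer codes can do better \cite{SS,DSS}, so the classical proof does not carry over. Hamada \cite{Ham} expressed $\Qs$ for the depolarizing channel in prime dimension as a regularized coherent information, maximized over projections on stabilizer codes only. Whether this restriction on the input loses anything has, to our knowledge, remained open.

Recent permutation-invariant codes tolerate more noise than all \emph{known} stabilizer codes \cite{BL,A+,KG}. To answer the question, however, one has to bound \emph{all} stabilizer codes, of all lengths, by an argument that fails for general codes.

We give such arguments, and answer Question~\ref{q:main} in the negative. The answer is negative already for the depolarizing channel on a single qudit of large prime dimension. It is also negative for qubit stabilizer codes, with channels acting on a few qubits at a time. We do not decide the case of channels acting on a single qubit.

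\subsection{Pauli channels and stabilizer codes}

Logarithms are binary, $H$ denotes both Shannon and von Neumann entropy, and $H_2$ is the binary entropy function. We also use the nondecreasing function $\Hb(x) = H_2(\min\{x,1/2\})$.

Let $d$ be a prime, let $\ell = \log d$, and let $G = \F_d^2$. Up to phases, the Pauli operators on $N$ qudits are indexed by $G^N$. Two of them commute when their indices are orthogonal under the standard symplectic form. Orthogonal complements will always refer to this form.

A distribution $\mu$ on $G^m$ defines a \emph{Pauli channel} on $m$ qudits, also denoted by $\mu$, which applies a random Pauli operator drawn from $\mu$. Its \emph{hashing rate} is
\[
R(\mu) \;=\; m\ell - H(\mu).
\]
The \emph{depolarizing channel} $\mu_{d,\e}$ has $m=1$. With probability $\e$ its error is uniform in $G$, and otherwise the error is zero. It maps $\rho$ to $(1-\e)\rho + \e I/d$.

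A \emph{stabilizer code} for $n$ uses of $\mu$ is given by a subspace $U \subseteq G^{mn}$ with $U \subseteq U^\perp$. The code is a joint eigenspace of the operators in $U$, and it encodes $k = mn - \dim U$ qudits. Its rate is $k\ell/n$. Its \emph{fidelity} is the entanglement fidelity under the best decoder, which may be an arbitrary quantum operation. We let $\Qs(\mu)$ be the supremum of the limiting rates of sequences of stabilizer codes with $n\to\infty$ and fidelity tending to $1$.

We use two coding theorems. The first is the hashing bound $\Qs(\mu) \ge R(\mu)$ \cite{BDSW,Got,Ham}. The second \cite{Llo,Dev} says that $Q$ is at least the \emph{coherent information} of any input state. This is the entropy of the output minus the entropy of the environment. The latter equals the joint entropy of the output and a reference system purifying the input.

\subsubsection{From codes to entropies}

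Let $Z \sim \mu^n$ be the error. The receiver can measure the \emph{syndrome} $Z \bmod U^\perp$, and has to find $Z \bmod U$. Set
\[
I(U) \;=\; k\ell - H\big(Z \bmod U \;\big|\; Z \bmod U^\perp\big).
\]
The next claim is standard (compare \cite{DSS,Ham}). A proof is included in Section~\ref{sec:remaining}.

\begin{lemma}\label{lem:fano}
The fidelity of a stabilizer code is at most the best probability of guessing $Z \bmod U$ from $Z \bmod U^\perp$. Consequently, $\Qs(\mu) \le \sup_{n,U} I(U)/n$.
\end{lemma}

For any subspace $U$, define
\[
h(U) \;=\; H\big(Z \mid Z \bmod U\big), \qquad\qquad D(U) \;=\; \ell \dim U - H\big(Z \bmod U^\perp\big).
\]
If $U \subseteq U^\perp$, the chain rule gives
\begin{equation}\label{eq:gain}
I(U) \;=\; n R(\mu) \;+\; h(U) \;-\; D(U).
\end{equation}
Here $h(U)$ is the gain from degeneracy: it is the part of the error that need not be identified. The term $D(U)$ is the loss caused by a nonuniform syndrome. Our task is to show that the gain cannot be much larger than the loss.

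\subsection{Noise and random sets of coordinates}

For a random variable $X$ with values in a finite set $\Omega$, let $\Ent(X) = \log|\Omega| - H(X)$. Let $S_t$ denote a random subset of $[n]$ that contains each element independently with probability $t$. Our starting point is the following inequality of Samorodnitsky.

\begin{theorem}[\cite{Sam}]\label{thm:sam}
Let $X$ be a random vector in $\{0,1\}^n$, and obtain $Y$ by flipping each of its bits independently with probability $p$. Then, for $t = (1-2p)^2$,
\[
\Ent(Y) \;\le\; \E_{S_t} \Ent\big(X_{S_t}\big).
\]
\end{theorem}

If $X$ is uniform in a linear code, the right hand side is the expected dimension of the part of the dual code supported on $S_t$. So an entropy which is hard to compute is replaced by a quantity from linear algebra. We will make a replacement of this kind for both $h(U)$ and $D(U)$.

For a subspace $U \subseteq G^n$ and $S \subseteq [n]$, let $G^S$ be the space of vectors supported on $S$, and put
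\[
U(S) \;=\; U \cap G^S, \qquad\qquad \nu_U(t) \;=\; \E \dim U(S_t).
\]
The support of a subspace is the union of the supports of its vectors. The following familiar properties are also proved in Section~\ref{sec:remaining}.

\begin{lemma}\label{lem:nu}
The function $\nu_U$ is nondecreasing and convex, and $\E\,|\supp U(S_t)| \le t\,\nu_U'(t)$.
\end{lemma}

\subsection{Main results}

Our first result is that, in large prime dimension, degeneracy is of almost no use to stabilizer codes.

\begin{theorem}\label{thm:qudit}
For every prime $d$ and every $0<\e<1/2$,
\[
\Qs(\mu_{d,\e}) \;\le\; R(\mu_{d,\e}) \;+\; 2\,\Hb\left(\frac{3}{(1-2\e)\log d}\right).
\]
\end{theorem}

General codes do not obey this bound. Let $\KL(a\,\|\,b)$ be the binary relative entropy, and let
\[
g(\e) \;=\; \sup_{0<s<1}\ \left[\, \e \log\frac{1}{1-s} \;-\; \KL(\e s \,\|\, s) \right].
\]

\begin{corollary}\label{cor:qudit}
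For $0<\e<1/2$, as $d \to \infty$ through the primes,
\[
\liminf\ \Big( Q(\mu_{d,\e}) - \Qs(\mu_{d,\e}) \Big) \;\ge\; g(\e).
\]
We have $g(\e)>0$ for $\e \ge 1/3$, and $\liminf_{\e \to 1/2}\, g(\e) \ge 1$.

In particular, for $1/3 \le \e<1/2$ and all sufficiently large primes $d$, stabilizer codes do not achieve the capacity of the depolarizing channel.
\end{corollary}

\begin{remark}
Taking $s = 0.8$ gives $g(0.4) > 0.15$. The dimension required by our estimates is very large: at $\e=0.4$, they need $\log d$ of about $2000$. The next two examples are small.
\end{remark}

We now turn to qubits. The channel $\mu_{2,\e}$ applies a nontrivial Pauli operator with probability $3\e/4$. Let $\tau_\e$ be the following Pauli channel on three qubits, in which the three steps are independent.
\begin{itemize}
\item The first qubit passes through $\mu_{2,\e}$.
\item With probability $1/2$, the second qubit suffers a uniformly random Pauli error and the third suffers a bit flip.
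\item With probability $1/2$, the third qubit suffers a phase flip.
\end{itemize}
The last two qubits implement a $50\%$ erasure channel, with the third qubit as its flag.

\begin{theorem}\label{thm:qubit}
Let $0 < 3\e/4 \le 1/10$. Then
\begin{enumerate}
\item $\Qs(\mu_{2,\e}) \;=\; \Qs(\tau_\e) \;=\; 1 - H(\mu_{2,\e})$.
\item $Q(\tau_\e) \;>\; 1 - H(\mu_{2,\e})$.
\end{enumerate}
\end{theorem}

Some restriction on the noise is necessary in the first claim, since stabilizer codes do beat hashing when $3\e/4$ is close to $0.19$ \cite{SS,DSS}.

Our last result shows that stabilizer codes may fail altogether on a Pauli channel of positive capacity.

\begin{theorem}\label{thm:zero}
There is a Pauli channel $\mu$ on nine qubits such that
\begin{enumerate}
\item Every stabilizer code with $k \ge 1$, for any number of uses of $\mu$, has fidelity at most $5/8$. In particular, $\Qs(\mu)=0$.
\item $Q(\mu) > 0$.
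\end{enumerate}
\end{theorem}

Tensor powers of this channel have $\Qs = 0$ and arbitrarily large $Q$.

\subsection{More on Theorems~\ref{thm:qudit} and \ref{thm:qubit}}

It helps to look first at the erasure channel, where the receiver is told the set $S$ of depolarized coordinates. Given $S$, the gain in (\ref{eq:gain}) is $\ell \dim U(S)$ and the loss is $\ell \dim U(S^c)$. On average, their difference is
\[
\ell\,\big(\nu_U(\e) - \nu_U(1-\e)\big),
\]
which is at most zero for $\e \le 1/2$. All that is used here is that the gain and the loss are values of one monotone function.

\subsubsection{Our argument}

When $S$ is hidden, we bound $h(U)$ from above and $D(U)$ from below in terms of this same function.

For qubits, we use two variants of Theorem~\ref{thm:sam}. Each is proved by replacing noise with erasure one coordinate at a time. They give $h(U) \le \nu_U(\alpha)$ and $D(U) \ge \nu_U(\beta)$ for explicit sampling rates $\alpha$ and $\beta$, and $\alpha\le\beta$ when the noise is small enough.

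For large $d$ the corresponding rate $\alpha$ tends to $1$, and this method gives nothing. We use instead the fact that a dimension is worth $\ell$ bits, while a set of coordinates is described by $n$ bits. If $\nu_U$ grows by at least $2n/\ell$ between $\e$ and $1-\e$, the code is already too lossy for the erasure channel, and hiding $S$ cannot make up for it. Otherwise $\nu_U$ is nearly flat. We show that then $h(U)$ is at most about $\ell\,\nu_U(\e)$, and $D(U)$ is at least about the same value.

This also explains why other codes do better. One stabilizer constraint divides the dimension of the code by $d$. A general code can give up just a constant fraction of the levels of each qudit, and thereby detect a constant fraction of the errors.

\subsubsection{Related work}

The known upper bounds on $Q$ for depolarizing channels, such as those in \cite{SSW,LLS,FKG}, apply to all codes, and so cannot separate $\Qs$ from $Q$. For qubits at low noise, \cite{LLS} comes within $O(\e^2\log(1/\e))$ of the hashing rate. For large $d$, \cite{FKG} comes within a constant of it. Converse bounds specific to stabilizer codes go back to \cite{Cle,Got}, and a converse based on an area theorem appears in \cite{MGP}. These do not reach the hashing rate. See \cite{AB+} for a recent study of stabilizer thresholds, and \cite{Ah+} for recent lower bounds on the threshold of the qubit depolarizing channel.

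Several of our tools are borrowed. The coordinate-by-coordinate proof of Theorem~\ref{thm:sam}, which we adapt in Lemma~\ref{lem:lower}, is due to Polyanskiy and Wu \cite{PW}. The weight enumerator bound in Lemma~\ref{lem:upper} is the four-letter form of an inequality of Samorodnitsky \cite{Sam2}; see also \cite{HSS,AHO}. The idea that random errors over a large alphabet behave like erasures, by a union bound over their locations, appears in \cite{RU}. Convexity of expected rank functions was applied to stabilizer codes on the erasure channel in \cite{DZ}.

On the side of achievability, symmetric side channels were used to improve rates for the depolarizing channel in \cite{SSW}. The input state in Theorem~\ref{thm:zero} follows the construction of Smith and Yard \cite{SY}. In both qubit examples a term of order $t\log(1/t)$ dominates a term of order $t$, a mechanism studied systematically in \cite{Sid}.

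\subsubsection*{Organization of the paper}

Section~\ref{sec:compare} contains the two comparisons for large fields. Theorem~\ref{thm:qudit} and Corollary~\ref{cor:qudit} are deduced in Section~\ref{sec:qudit}. Sections~\ref{sec:qubit} and~\ref{sec:zero} prove Theorems~\ref{thm:qubit} and~\ref{thm:zero}. The two lemmas of the introduction are left to Section~\ref{sec:remaining}.

\section{Noise and erasures over a large field}\label{sec:compare}

In this section $\mu = \mu_{d,\e}$, and $U$ is any subspace of $G^n$. We write $\nu$ for $\nu_U$. We generate the error in two steps: first choose $S = S_\e$, and then choose $Z$ uniformly in $G^S$.

\subsection{A lower bound on the loss}

\begin{proposition}\label{pro:loss}
For every $0 < t \le 1-\e$,
\[
D(U) \;\ge\; \ell\,\nu(t) \;-\; n\,\Hb\left(\frac{t\,\nu'(t)}{n}\right).
\]
\end{proposition}

\begin{proof}
Keep each element of $S^c$ independently with probability $t/(1-\e)$. The resulting set $T$ is disjoint from $S$ and is distributed as $S_t$. Let $J = \supp U(T)$. Since $J \subseteq T$, we have $U(T) = U(J)$. Thus the set $J$ determines the subspace $U(T)$.

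We identify the syndrome $Z \bmod U^\perp$ with the linear functional $u \mapsto \langle u, Z\rangle$ on $U$. This functional vanishes on $U(J)$, because $Z$ is supported outside $J$. Given $J$, it therefore takes at most $d^{\,\dim U - \dim U(J)}$ values. Hence
\[
H\big(Z \bmod U^\perp\big) \;\le\; H(J) + \ell\,\big(\dim U - \nu(t)\big).
\]
By subadditivity of entropy and concavity of $H_2$, any random subset $J$ of $[n]$ satisfies
\begin{equation}\label{eq:set}
H(J) \;\le\; n\,\Hb\left(\frac{\E|J|}{n}\right).
\end{equation}
It remains to apply the bound $\E|J| \le t\,\nu'(t)$ of Lemma~\ref{lem:nu}.
\end{proof}

\subsection{An upper bound on the gain}

\begin{proposition}\label{pro:gain}
For every $0 < \delta \le 1-\e$,
\[
h(U) \;\le\; \ell\,\nu(\e) \;+\; n\,\Hb\left(\frac{\nu(\e+\delta) - \nu(\e)}{\delta n} + \frac{1}{\delta\ell}\right).
\]
\end{proposition}

We need some notation. Let $\pi: G^n \to G^n/U$ be the quotient map, and let $\sigma = \pi(Z)$. For $B \subseteq [n]$ put
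\[
r(B) \;=\; \dim \pi\big(G^B\big) \;=\; 2|B| - \dim U(B).
\]
Let $S'$ be an independent sample from the conditional distribution of $S$ given $\sigma$, and let
\[
\Delta \;=\; r(S \cup S') - r(S).
\]
The first lemma below says that $S$ and $S'$ span almost the same subspace of $G^n/U$. The second says that, if $\nu$ is nearly flat, then they are almost the same set.

\begin{lemma}\label{lem:span}
$\E \Delta \le n/\ell$.
\end{lemma}

\begin{lemma}\label{lem:close}
$\delta \cdot \E\,|S \,\triangle\, S'| \;\le\; \nu(\e+\delta) - \nu(\e) + \E\Delta$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pro:gain}]
Given $S$ and $\sigma$, the error is uniform in a coset of $U(S)$. Hence
\[
h(U) \;\le\; H(Z \mid \sigma, S) + H(S \mid \sigma) \;=\; \ell\,\nu(\e) + H(S \mid \sigma).
\]
By conditional independence, $H(S \mid \sigma) = H(S \mid \sigma, S') \le H(S \,\triangle\, S')$. Now apply (\ref{eq:set}) and the two lemmas.
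\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:span}]
Given $S$, the vector $\sigma$ is uniform in $\pi(G^S)$. So, for any fixed set $B$,
\[
\Pr\big\{\sigma \in \pi(G^B) \;\big|\; S\big\} \;=\; \frac{|\pi(G^S) \cap \pi(G^B)|}{|\pi(G^S)|} \;=\; d^{\,r(B) - r(S \cup B)}.
\]
The pair $(S,S')$ is exchangeable, and $\sigma \in \pi(G^{S'})$ with probability one. Therefore
\[
\E\, d^{\Delta} \;=\; \E\, d^{\,r(S\cup S') - r(S')} \;\le\; \sum_{B \subseteq [n]} \E\Big[ \mathbf 1\big\{\sigma \in \pi(G^B)\big\}\cdot d^{\,r(S \cup B) - r(B)}\Big] \;=\; 2^n.
\]
The claim follows from Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:close}]
Let $T$ be distributed as $S_\delta$, independently of $(S,S')$, and let $B = T \cap (S' \setminus S)$. Then $r(S \cup B) \le r(S \cup S') = r(S) + \Delta$. Consequently,
\begin{align*}
\dim U(S \cup T) \;\ge\; \dim U(S \cup B) &\;=\; 2|S| + 2|B| - r(S \cup B)\\
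&\;\ge\; \dim U(S) + 2|B| - \Delta.
\end{align*}
We take expectations. The set $S \cup T$ is distributed as $S_t$ with $t=\e+\delta-\e\delta$, so the left hand side contributes at most $\nu(\e+\delta)$. By exchangeability, $2\E|B| = 2\delta\,\E|S' \setminus S| = \delta\,\E|S \,\triangle\, S'|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:qudit}}\label{sec:qudit}

By Lemma~\ref{lem:fano} and (\ref{eq:gain}), it suffices to show that every $U$ satisfies
\[
h(U) - D(U) \;\le\; 2n\,\Hb\left(\frac{3}{\delta\ell}\right), \qquad \mbox{where } \delta = 1-2\e.
\]
Note that $\e + \delta = 1-\e$. Set
\[
x \;=\; \frac{\ell}{n}\,\big(\nu(1-\e) - \nu(\e)\big).
\]

Suppose first that $x \ge 2$. We use Proposition~\ref{pro:gain}, and Proposition~\ref{pro:loss} with $t = 1-\e$, bounding $\Hb$ by $1$ in both. This gives
\[
h(U) - D(U) \;\le\; \ell\,\nu(\e) - \ell\,\nu(1-\e) + 2n \;=\; (2-x)\,n \;\le\; 0.
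\]

Suppose now that $x<2$. By convexity, $\nu'(\e) \le xn/(\delta\ell)$. We use Proposition~\ref{pro:gain} again, and Proposition~\ref{pro:loss} with $t = \e$. The terms $\ell\,\nu(\e)$ cancel, and we are left with
\[
h(U) - D(U) \;\le\; n\,\Hb\left(\frac{x+1}{\delta\ell}\right) + n\,\Hb\left(\frac{\e x}{\delta\ell}\right) \;\le\; 2n\,\Hb\left(\frac{3}{\delta\ell}\right).
\]
This proves the theorem. \qed

\subsection{Proof of Corollary~\ref{cor:qudit}}

Fix $0<s<1$, and let $s_d = \lfloor sd \rfloor/d$. As the input to one use of the channel, take the maximally mixed state on a subspace of dimension $K = (1-s_d)\,d$.

The output is a mixture of the maximally mixed states on this subspace and on its orthogonal complement, with weights $1-\e s_d$ and $\e s_d$. Its entropy is
\[
H_2(\e s_d) + (1-\e s_d)\log K + \e s_d \log (s_d\, d) \;=\; \ell - \KL(\e s_d \,\|\, s_d).
\]
The joint state of the output and the reference is a mixture of a pure state, with weight $1-\e$, and the maximally mixed state in dimension $Kd$. Its entropy is at most
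\[
H_2(\e) + \e\log(Kd) \;=\; H_2(\e) + 2\e\ell + \e \log(1-s_d).
\]
On the other hand, with $\e' = \e(1-d^{-2})$,
\[
H(\mu_{d,\e}) \;=\; H_2(\e') + \e'\log(d^2-1) \;=\; H_2(\e) + 2\e\ell + o(1).
\]
Hence the coherent information of this input is at least
\[
R(\mu_{d,\e}) \;+\; \e\log\frac{1}{1-s} \;-\; \KL(\e s\,\|\,s) \;-\; o(1).
\]
Together with Theorem~\ref{thm:qudit}, this proves the first claim.

As $s \to 0$, the expression in the definition of $g(\e)$ equals
\[
\frac{s}{\ln 2}\,\big(2\e - 1 - \e\ln\e\big) + O(s^2).
\]
The function $2\e-1-\e\ln\e$ increases on $(0,1)$, and at $\e = 1/3$ it equals $(\ln 3 - 1)/3 > 0$. So $g(\e)>0$ for $\e \ge 1/3$.

Finally, at $\e = 1/2$ the same expression equals
\[
\frac s2 \;-\; \Big(1-\frac s2\Big)\log\Big(1-\frac s2\Big) \;+\; \frac{1-s}{2}\,\log(1-s),
\]
which tends to $1$ as $s \to 1$. For each fixed $s$ the expression is continuous in $\e$, and the last claim follows. \qed

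\section{Proof of Theorem~\ref{thm:qubit}}\label{sec:qubit}

In this section and the next, $d=2$ and $\ell=1$. Both sections use two identities of linear algebra.

First, computing the rank of the symplectic pairing between two subspaces $U$ and $\Lambda$ in two ways gives
\begin{equation}\label{eq:dual}
\dim\big(U^\perp \cap \Lambda\big) \;=\; \dim\Lambda - \dim U + \dim\big(U \cap \Lambda^\perp\big).
\end{equation}
Second, split the coordinates into two groups. Let $L$ be a subspace supported on the first group, and $M$ a subspace supported on the second. For any subspace $A$, let
\[
A_M \;=\; \big\{x :\ (x,y) \in A \mbox{ for some } y \in M\big\}.
\]
Projecting $A \cap (L \oplus M)$ to the first group of coordinates gives
\begin{equation}\label{eq:minor}
\dim\big(A \cap (L \oplus M)\big) \;=\; \dim\big(A_M \cap L\big) + \dim\big(A \cap M\big).
\end{equation}

\subsubsection*{Notation}

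\begin{itemize}
\item Let $\mu = \mu_{2,\e}$, and let $p = 3\e/4$.
\item Let $\gamma = \sum_{z \in G}\sqrt{\mu(z)\mu(z+a)}$ for a nonzero $a \in G$. That is, $\gamma = 1 - \big(\sqrt{1-p} - \sqrt{p/3}\,\big)^2$.
\item Let $\alpha = \log_4(1+3\gamma)$, and let $\beta = 1 - \e + \e\ln\e$.
\end{itemize}

As $\e$ grows, $\alpha$ increases and $\beta$ decreases. At $p = 1/10$ we have $\alpha < 0.582$ and $\beta > 0.598$. Hence $\alpha \le \beta$ in the range of the theorem.

\subsection{Proof of the first claim}

The proof rests on the following two bounds, valid for every subspace $A \subseteq G^n$.

\begin{lemma}\label{lem:upper}
$h(A) \;\le\; \nu_A(\alpha)$.
\end{lemma}

\begin{lemma}\label{lem:lower}
For $0 \le t \le \beta$, we have $h(A) \;\ge\; \nu_A(1-t) + n\,\big(H(\mu) - 2 + 2t\big)$.
\end{lemma}

We derive the claim first. Hashing gives $\Qs(\mu) \ge 1 - H(\mu)$. Fixing the last two qubits of each use of $\tau_\e$ gives $\Qs(\tau_\e) \ge \Qs(\mu)$. So it suffices to show that $I(U) \le n(1-H(\mu))$ for every stabilizer code $U \subseteq G^{3n}$ used on $\tau_\e$.

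Write the error as $(Z,Z')$, where $Z \in G^n$ is the depolarizing error and $Z' \in G^{2n}$. Reveal to the receiver the uses in which the second qubit was erased. This can only decrease the conditional entropy in the definition of $I(U)$. Given this information, $Z'$ is a known vector plus a uniform element of a subspace $M \subseteq G^{2n}$.

The subspace $M$ is a direct sum over the qubits. On each second qubit the summand is $G$ or $0$, with equal probabilities. On each third qubit it is the line spanned by the phase flip, which is its own orthogonal complement. Hence $M^\perp$ is distributed as $M$, and $\E\dim M = 2n$.

For a subspace $A \subseteq G^{3n}$, define
\[
h^*(A) \;=\; H\big(Z,Z' \;\big|\; (Z,Z') \bmod A,\ M\big), \qquad \nu^*_A(t) \;=\; \E\dim\Big(A \cap \big(G^{S_t} \oplus M\big)\Big).
\]
Fix $M$ and the coset of $(Z,Z')$ modulo $A$. The possible values of $Z$ form a coset of $A_M$, and each of them is compatible with exactly $|A \cap M|$ values of $Z'$. This observation and (\ref{eq:minor}) give, respectively,
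\[
h^*(A) = \E_M\Big[h(A_M) + \dim(A\cap M)\Big], \qquad \nu^*_A(t) = \E_M\Big[\nu_{A_M}(t) + \dim(A\cap M)\Big].
\]
So both lemmas remain true with $h^*$ and $\nu^*$ in place of $h$ and $\nu$. We apply the first to $U$, and the second to $U^\perp$ with $t=\alpha$:
\begin{align*}
I(U) &\;\le\; k - h^*\big(U^\perp\big) + h^*(U)\\
&\;\le\; k - \nu^*_{U^\perp}(1-\alpha) + \nu^*_U(\alpha) - n\,\big(H(\mu) - 2 + 2\alpha\big).
\end{align*}
The orthogonal complement of $G^{S_{1-\alpha}} \oplus M$ is distributed as $G^{S_\alpha} \oplus M$. Hence, by (\ref{eq:dual}),
\[
\nu^*_{U^\perp}(1-\alpha) \;=\; 2(1-\alpha)n + 2n - \dim U + \nu^*_U(\alpha).
\]
Substituting this and $k = 3n - \dim U$, we obtain $I(U) \le n(1-H(\mu))$, as required.

We now prove the two lemmas.

\subsubsection*{Proof of Lemma~\ref{lem:upper}}

Let $C$ range over the cosets of $A$. Shannon entropy is at most the R\'enyi entropy of order $1/2$. Applying this inside each coset, and then Jensen's inequality, we get
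\[
h(A) \;\le\; \sum_C \mu^n(C)\,\log\frac{\big(\sum_{z \in C}\sqrt{\mu^n(z)}\big)^2}{\mu^n(C)} \;\le\; \log\sum_C\Big(\sum_{z\in C}\sqrt{\mu^n(z)}\Big)^2 \;=\; \log\sum_{a \in A}\gamma^{|\supp a|}.
\]
For $w \in [0,1]^n$, let
\[
W(w) \;=\; \sum_{a \in A}\ \prod_{j \in \supp a} w_j \;=\; \E\,|A(S)|,
\]
where $S$ contains each $j$ independently with probability $w_j$.

Fix all the variables except $w_i$, and write $W_0$, $W_\gamma$, $W_1$ for the values of $W$ at $w_i = 0,\gamma,1$. Adding one coordinate to $S$ multiplies $|A(S)|$ by at most $4$. Hence $W_1 = (1+x)W_0$ and $W_\gamma = (1+\gamma x)W_0$, for some $0 \le x \le 3$.

The concave function $(1+x)^\alpha$ agrees with $1+\gamma x$ at $x=0$ and at $x=3$, so it is at least as large between these points. This gives
\[
\log W_\gamma \;\le\; (1-\alpha)\log W_0 + \alpha\log W_1.
\]
Applying this to each coordinate in turn, we obtain $\log W(\gamma,\ldots,\gamma) \le \E\log|A(S_\alpha)| = \nu_A(\alpha)$. \qed

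\subsubsection*{Proof of Lemma~\ref{lem:lower}}

Let $X$ be any random vector in $G^n$, and let $Y = X+Z$ with $Z \sim \mu^n$ independent of $X$. We will prove the following reverse form of Theorem~\ref{thm:sam}:
\begin{equation}\label{eq:reverse}
\Ent(Y) \;\ge\; \E_{S_t}\Ent\big(X_{S_t}\big) \qquad \mbox{for } 0\le t \le \beta.
\end{equation}

Consider one coordinate first. Let $\psi(x) = x\ln x - x + 1$, so that $\beta = \psi(\e)$. We claim that
\[
F(x) \;=\; \psi\big(\e + (1-\e)x\big) - \beta\,\psi(x)
\]
is nonnegative for $x \ge 0$. We have $F(0) = F(1) = F'(1) = 0$. The function
\[
x F''(x) \;=\; \frac{(1-\e)^2\,x}{\e + (1-\e)x} - \beta
\]
is strictly increasing, and is negative near zero. If it were negative on all of $(0,1)$, strict concavity would give $F(0)<0$. So there is an $x_0<1$ such that $F$ is concave on $[0,x_0]$ and convex on $[x_0,\infty)$. Convexity gives $F \ge 0$ on $[x_0,\infty)$, and then concavity gives $F \ge 0$ on $[0,x_0]$.

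If $n=1$ and $X$ has density $f$ with respect to the uniform measure on $G$, then $Y$ has density $\e + (1-\e)f$. Also, $\Ent(X)$ is the average of $\psi(f)/\ln 2$. Therefore
\begin{equation}\label{eq:one}
\Ent(Y) \;\ge\; \beta\,\Ent(X) \qquad \mbox{when } n=1.
\end{equation}

For general $n$, let $S = S_t$, and put
\[
e_i \;=\; \E_S\,\Ent\big(Y_1,\ldots,Y_i,\ X_{S \cap \{i+1,\ldots,n\}}\big).
\]
With $V = \big(Y_1,\ldots,Y_{i-1},\, X_{S \cap \{i+1,\ldots,n\}}\big)$, the chain rule gives
\[
e_i - e_{i-1} \;=\; \E_S\Big[\big(2 - H(Y_i \mid V)\big) \;-\; t\,\big(2 - H(X_i \mid V)\big)\Big].
\]
Since $Z_i$ is independent of $(X_i,V)$, we may apply (\ref{eq:one}) given each value of $V$. Hence $e_i \ge e_{i-1}$. The inequality $e_n \ge e_0$ is (\ref{eq:reverse}).

Now let $X$ be uniform in $A$. Then
\[
H(Y) \;=\; \dim A + nH(\mu) - h(A), \qquad\qquad H(X_S) \;=\; \dim A - \dim A(S^c).
\]
So (\ref{eq:reverse}) reads $2n - nH(\mu) + h(A) \ge 2tn + \nu_A(1-t)$, which is the lemma. \qed

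\subsection{Proof of the second claim}

We send $\ket 0$ on the third qubit. The receiver then knows whether the second qubit was erased, and the coherent information is the average of its values in the two cases.

For a small $t>0$ and $x \in \{0,1\}$, let $\ket{v_x} = \sqrt{1-t}\,\ket 0 + (-1)^x\sqrt t\,\ket 1$. Prepare the reference and the first two qubits in the state
\[
\frac{1}{\sqrt 2}\sum_{x \in \{0,1\}} \ket x \otimes \ket x \otimes \ket{v_x}.
\]

Suppose the second qubit is received. The output is block diagonal in the value $b$ of the first qubit, which is uniform. Given $b$, the second qubit is in the state
\[
\Big(1-\frac\e2\Big)\proj{v_b} + \frac\e2\,\proj{v_{1-b}}.
\]
The determinant of this state is $c\,t(1-t)$, where $c = 1-(1-\e)^2 > 0$, and its smaller eigenvalue is at least the determinant. So the output has entropy at least $1 + H_2\big(c\,t(1-t)\big)$. The joint state of the output and the reference is a mixture of four pure states with weights $\mu$, and has entropy at most $H(\mu)$.

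Suppose the second qubit is erased. Then the first qubit and the reference are in a mixture of Bell states with weights $(1-t)\mu + t\mu'$, where $\mu'$ is $\mu$ shifted by a phase flip. The output has entropy $1$. Since $\mu$ has full support, the joint entropy is $H(\mu) + O_\e(t)$.

Averaging the two cases,
\[
Q(\tau_\e) \;\ge\; 1 - H(\mu) + \frac12\,H_2\big(c\,t(1-t)\big) - O_\e(t).
\]
The third term is of order $t\log(1/t)$. So the right hand side exceeds $1-H(\mu)$ when $t$ is small enough. \qed

\section{Proof of Theorem~\ref{thm:zero}}\label{sec:zero}

The channel acts on two registers $\mathsf A$ and $\mathsf B$, of two qubits each, and on five flag qubits. It makes two independent random choices.
\begin{itemize}
\item A subspace $L \subseteq G^2$. With probability $1/4$ we take $L = 0$. Otherwise we take $L = P^\perp$, where $P$ is uniform among the $15$ nonzero elements of $G^2$.
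\item A subspace $L' \subseteq G^2$, which is $0$ or $G^2$ with equal probabilities.
\end{itemize}
The error on $\mathsf A$ is uniform in $L$, and the error on $\mathsf B$ is uniform in $L'$. The pair $(L,L')$ takes $32$ values, which we label by five-bit strings. The flag qubits suffer bit flips according to this label, and independent uniformly random phase flips. This defines a Pauli channel $\mu$ on nine qubits.

\subsection{Proof of the first claim}

We again compare two channels one use at a time. The inequality for a single use is the following.

\begin{lemma}\label{lem:mono}
For a subspace $A \subseteq G^2$, let $\Phi(A) = \E\dim(A \cap L) - \E\dim(A \cap L^\perp)$. If $A \subseteq A'$, then $\Phi(A) \le \Phi(A')$.
\end{lemma}

\begin{proof}
Let $j = \dim A$. We have $P \in A$ with probability $(2^j-1)/15$. The dimension of $A \cap P^\perp$ is $j$ if $P \in A^\perp$, which has probability $(2^{4-j}-1)/15$, and is $j-1$ otherwise. Hence
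\[
\Phi(A) \;=\; \frac34\left(j - 1 + \frac{2^{4-j} - 2^j}{15}\right) - \frac j4.
\]
For $0 \le j \le 3$, the increment from $j$ to $j+1$ is
\[
\frac34\left(1 - \frac{2^{3-j} + 2^j}{15}\right) - \frac14 \;\ge\; \frac34\cdot\frac{6}{15} - \frac14 \;>\; 0. \qedhere
\]
\end{proof}

Let $U \subseteq G^{9n}$ be a stabilizer code with $k \ge 1$. Reveal all the labels to the receiver, which can only increase the guessing probability in Lemma~\ref{lem:fano}. The error is then a known vector plus a uniform element of a subspace
\[
\Lambda \;=\; L_1 \oplus \cdots \oplus L_n \oplus M_0.
\]
Here the $L_i$ are independent copies of $L$. The subspace $M_0$ accounts for the registers $\mathsf B$ and the flags. It is independent of the $L_i$, and $M_0^\perp$ is distributed as $M_0$.

Let
\[
\kappa(\Lambda) \;=\; \dim\big(U^\perp \cap \Lambda\big) - \dim\big(U \cap \Lambda\big).
\]
Given the labels and the syndrome, the error modulo $U$ is uniform among $2^{\kappa(\Lambda)}$ values. So the fidelity is at most $\E\, 2^{-\kappa(\Lambda)}$. Adding the identities (\ref{eq:dual}) for $\Lambda$ and for $\Lambda^\perp$ gives
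\begin{equation}\label{eq:clean}
\kappa(\Lambda) + \kappa\big(\Lambda^\perp\big) \;=\; 2k.
\end{equation}

We now replace $L_i$ by $L_i^\perp$, for $i = 1,\ldots,n$ in turn. At step $i$, condition on the direct sum $M$ of all the other summands. By (\ref{eq:minor}), the replacement lowers the expectation of $\kappa$ by
\[
\Phi\big((U^\perp)_M\big) - \Phi\big(U_M\big).
\]
This is nonnegative by Lemma~\ref{lem:mono}, because $U_M \subseteq (U^\perp)_M$. After the last step the subspace is distributed as $\Lambda^\perp$. Hence $\E\kappa(\Lambda) \ge \E\kappa(\Lambda^\perp)$, and (\ref{eq:clean}) gives $\E\kappa(\Lambda) \ge k$.

On the interval $0 \le \kappa \le 2k$, the convex function $2^{-\kappa}$ lies below its chord, which is decreasing. We conclude that the fidelity is at most $(1+4^{-k})/2 \le 5/8$. \qed

\subsection{Proof of the second claim}

We send $\ket 0$ on the flag qubits. The receiver then learns $(L,L')$, and the coherent information is an average over this pair.

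If $L = P^\perp$, the noise on $\mathsf A$ annihilates all Pauli operators except $I$ and $P$. This is equivalent to measuring $P$ and giving the receiver only the outcome $b$. The environment keeps the measured register, which we denote by $\mathsf A_P$. If $\mathsf A$ was in the state $\rho$, then $\mathsf A_P$ is in the state $\rho^P = (\rho + P\rho P)/2$.

Let $\phi_0$ be the tensor square of the qubit state with Bloch vector $(1,1,1)/\sqrt3$. Then $|\langle\phi_0|P|\phi_0\rangle| \le 1/\sqrt3$ for all $15$ choices of $P$. Complete $\phi_0$ to an orthonormal basis $\phi_0,\ldots,\phi_3$. Let $v$ be a bit which equals $1$ with probability $t$, and send on $\mathsf{AB}$ the state
\[
\frac{1}{\sqrt3}\sum_{j=1}^3 \ket{\phi_j}\otimes\ket j \quad \mbox{if } v = 0, \qquad\qquad \ket{\phi_0}\otimes\ket 0 \quad \mbox{if } v = 1.
\]
The input is the mixture of these two states. Note that $\mathsf B$ determines $v$.

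If $L = 0$, the coherent information is $H_2(t)$ when $\mathsf B$ is received, and $H(\mathsf A) - H(\mathsf B) = 0$ when $\mathsf B$ is erased.

If $L = P^\perp$, the two corresponding values are
\[
H(b,\mathsf B) - H(\mathsf A_P) \qquad \mbox{and} \qquad H(b) - H(\mathsf A_P,\mathsf B).
\]
Given $v$ and $b$, the state of $\mathsf A_P\mathsf B$ is pure. So $H(\mathsf A_P,\mathsf B) = H(v,b)$, and $H(b,\mathsf B) = H(v,b) + H(\mathsf A_P \mid v,b)$. Since $\mathsf A_P$ determines $b$, the sum of the two values is
\[
H(b) + H(\mathsf A_P \mid v,b) - H(\mathsf A_P) \;\ge\; H(\mathsf A_P \mid v) - H(\mathsf A_P) \;=\; -I(v;\mathsf A_P).
\]

To bound this mutual information, let $\rho_0 = (I - \proj{\phi_0})/3$ and $\rho_1 = \proj{\phi_0}$ be the two states of $\mathsf A$. The smallest eigenvalue of $\rho_0^P$ is
\[
\frac{1 - |\langle\phi_0|P|\phi_0\rangle|}{6} \;>\; \frac1{16}.
\]
So the relative entropy of $\rho_1^P$ with respect to $\rho_0^P$ is at most $4$. The quantity $I(v;\mathsf A_P)$ is at most the average relative entropy of $\rho_v^P$ with respect to any fixed state. Choosing that state to be $\rho_0^P$ gives $I(v;\mathsf A_P) \le 4t$.

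Altogether,
\[
Q(\mu) \;\ge\; \frac18\,H_2(t) - \frac38\cdot 4t \;\ge\; \frac t8\,\Big(\log\frac1t - 12\Big).
\]
Taking $t = 2^{-13}$, we get $Q(\mu) \ge 2^{-16}$. \qed

\section{Remaining proofs}\label{sec:remaining}

\subsection{Proof of Lemma~\ref{lem:fano}}

Encode half of a maximally entangled state $\Psi$ of Schmidt rank $K = d^k$. Errors with different syndromes take the code to orthogonal subspaces. So the receiver may measure the syndrome without disturbing the state, and return to the code space by a fixed Pauli operator for that syndrome.

The result is one of the $K^2$ generalized Bell states $\Psi_c$. Given the syndrome, the index $c$ is in bijection with $Z \bmod U$. For any decoding operation $\mathcal D$, consider the numbers
\[
q_c \;=\; \big\langle\Psi\big|\,({\rm id}\otimes\mathcal D)\big(\proj{\Psi_c}\big)\,\big|\Psi\big\rangle.
\]
They are nonnegative. Their sum is $\operatorname{tr}\mathcal D(I)/K = 1$, because $\sum_c \proj{\Psi_c} = I\otimes I$. Hence the fidelity, given the syndrome, is at most the largest conditional probability of a value of $c$. This proves the first statement.

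If the fidelity is $F$, Fano's inequality now gives
\[
H\big(Z \bmod U \;\big|\; Z \bmod U^\perp\big) \;\le\; 1 + (1-F)\cdot 2k\ell.
\]
That is, $(2F-1)\,k\ell \le I(U)+1$. Dividing by $n$, and letting $n \to \infty$ and $F \to 1$, proves the second statement. \qed

\subsection{Proof of Lemma~\ref{lem:nu}}

Let $\partial_i(S) = \dim U(S \cup \{i\}) - \dim U(S \setminus \{i\})$. This is the dimension of the projection of $U(S\cup\{i\})$ to coordinate $i$. So it is nonnegative, and nondecreasing in $S$.

Differentiating the polynomial $\nu_U$ gives $\nu_U'(t) = \sum_i \E\,\partial_i(S_t)$. Hence $\nu_U'$ is nonnegative and nondecreasing.

Finally, $i$ lies in the support of $U(S)$ exactly when $i \in S$ and $\partial_i(S) \ge 1$. Since $\partial_i(S)$ does not depend on whether $i \in S$,
\[
\E\,|\supp U(S_t)| \;=\; t\,\sum_i \Pr\big\{\partial_i(S_t) \ge 1\big\} \;\le\; t\,\nu_U'(t).
\]
This completes the proof. \qed

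\end{document}
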